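# Rigidity of critical sets with bounded geometry.

Claude

*Autonomous unpublished manuscript*

## §1. Introduction.

The Renormalization Conjecture predicts that the fine geometry of a critical set $\omega(c)$ is dictated by combinatorics. In Sullivan's terms [Su], a combinatorial class of maps is a large Teichmüller space, which should collapse to a point when the maps are restricted to their critical sets. It does not always collapse. The quadratic Fibonacci maps, whose Teichmüller space was constructed by Lyubich [L], have decaying scaling factors, and the constant in their asymptotics is a smooth invariant [LM]. Clark and van Strien [CS, §1.1] conjectured that if $\omega(c)$ is minimal and has bounded geometry, then the conjugacy between two $C^3$ maps is differentiable at $c$.

Our goal is to prove a strong form of this conjecture. Let $P$ be an invariant Cantor set with bounded geometry, as defined in §2. It may contain any positive number of critical points, of any integer orders, and the map need only be defined near $P$. We show that *a combinatorial equivalence between two such sets is $C^{1+\alpha}$, and the global conjugacy is $C^{1+\alpha}$ at every point of $P$* (Theorem I and Corollary 14).

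We also find the smoothness needed for this. *The class $C^{1+\gamma}$ suffices if $\gamma$ exceeds the dimension of the two sets, and rigidity can fail for every $\gamma<\dim P$* (Theorem II). For period doubling the threshold is thus $1.538\ldots$ The same proof gives rigidity of invariant quasicircles of bounded type with any number of critical points, in particular of the boundaries of all bounded type Siegel disks of rational maps.

Rigidity was known in several special families:

- unimodal solenoids of bounded type, analytic [Su], [M1] and then $C^2$ with a quadratic critical point [MP];
- analytic multimodal solenoids with quadratic critical points [Sm1] (see also [CT]), and analytic Fibonacci maps of higher even order [Sm2];
- circle maps [FM], [GY];
- quasicircles with one critical point [M2], [Li].

These proofs rest on complex bounds for a renormalization adapted to the combinatorics. We use neither a renormalization operator nor polynomial-like extensions.

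As in [L], we continue the maps to the plane in an asymptotically conformal way. In §3 we show that the continuation expands the hyperbolic metric outside $P$. The main step is §4, where every complex orbit of one map is shown to be shadowed by an orbit of the other, at bounded hyperbolic distance. The shadowing correspondence need not be continuous, or even single-valued. Nevertheless its blow-ups are quasi-conformal homeomorphisms, and recurrence of the critical point forces them to be affine (§§5, 6). The same argument, applied to vector fields, gives an exponential rate. The last section contains the counterexample.

We write qc and qs for "quasi-conformal" and "quasi-symmetric".

**Remark 1.** The term "bounded geometry" is not defined in the conjecture of [CS]. Our definition includes a bound on the combinatorics, and so excludes arbitrarily long saddle-node cascades. Non-integer orders are not covered either.

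**Remark 2.** Expansion of the hyperbolic metric, geometric limits, and the use of critical points to rule out invariant line fields are ideas of McMullen [M1]; compare also [Sh]. Shadowing by lifting paths is classical for expanding coverings, see [IS]. An infinitesimal proof of exponential convergence, in a different setting, appears in [Sm2].

## §2. Bounded geometry and complex pull-backs.

**The maps.** We consider systems $(f,P)$ of two kinds. In both, $P$ lies on a curve $\Gamma$ and contains a critical point.

**(R)** $\Gamma=\mathbb R$, $P$ is a Cantor set, and $f$ is a real map defined near $P$, with $fP\subset P$. Near each $x\in P$ we have $f(y)=\psi(\phi(y)^\ell)$, where $\ell=\ell(x)\ge1$ is an integer, $\phi(x)=0$, and $\phi,\psi$ are local $C^{1+\gamma}$ diffeomorphisms, $0<\gamma\le1$.

**(C)** $P=\Gamma\subset\mathbb C$ is a quasicircle. The map $f$ is holomorphic near $\Gamma$ and restricts to an orientation preserving homeomorphism of $\Gamma$, with rotation number of bounded type.

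The two components of the complement of $\Gamma$ are called *sides*. We write $z_k=f^kz$, and $tB$ for the disk concentric with $B$ and $t$ times larger. The letter $C$ denotes various constants.

**Bounded geometry.** This means that there are open arcs $J_n(x)\subset\Gamma$ containing $x$, for $x\in P$ and $n\ge0$, and integers $q_n\geq 1$ with $2q_n\le q_{n+1}\le Cq_n$, which have the following properties. Put $\rho_n(x)=\operatorname{diam}J_n(x)$ and $B_n(x)=B(x,\rho_n(x))$.

**(B1)** If $J_{n+1}(y)$ meets $J_{n+1}(x)$, then $\Gamma\cap3B_{n+1}(y)\subset J_n(x)$. Moreover $\rho_0\asymp1$, $\rho_{n+1}\ge\rho_n/C$, and $P\cap J_n(x)\not\subset J_{n+1}(x)$.

**(B2)** The pull-back of $J_n(x_k)$ to $x$, taken in $\Gamma$, lies in $J_n(x)$. For $k\le q_n$ it contains $J_{n+1}(x)$.

**(B3)** Among any $q_n$ consecutive points of an orbit in $P$, at most $C$ lie in a given $J_n(y)$, and at least one lies in $J_n(c)$. Here $c$ is a marked critical point. In case (C) we require this for all critical points.

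In case (R) we also require that two intervals of the same level be equal or disjoint. Then $P$ is porous, so its upper box dimension $\dim P$ is less than 1. *Until §7 we assume in case (R) that $\gamma>\dim P$.* All $C^2$ maps qualify. The conditions survive *thinning*, that is, keeping only the levels $0,p,2p,\dots$

Two systems with bounded geometry and the same $q_n$ are *equivalent* if there is an order preserving conjugacy $h:P\to\tilde P$ which preserves local degrees and satisfies
$$h(P\cap J_n(x))=\tilde P\cap\tilde J_n(hx).$$
In case (C) we also ask that corresponding critical points have the same number of branches of $f^{-1}\Gamma$ on each side. Objects related to $\tilde f$ carry a tilde.

**Examples.** *Solenoids.* Let a $C^2$ interval map, with critical points of integer orders, have nested cycles of restrictive intervals with periods $q_n$, where $2\le q_{n+1}/q_n\le C$. Let $P$ be their intersection and let $J_n$ be the interiors of these intervals, starting from a deep level. Then (B2) and (B3) are evident.

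By the real bounds ([MS, Ch. VI], [SV]), the maps $f^k:J_n(x)\to J_n(x_k)$ with $k\le Cq_n$ are compositions of boundedly many power maps and diffeomorphisms of bounded distortion. Hence, for fixed $m$, no piece $P\cap J_{n+m}$ is very small in $J_n$. Otherwise the critical piece would be small too, and its return map would contract it. Nor is a point of $P$ very close to $\partial J_n$, since its returns would follow a periodic boundary point and trap a whole piece near it. This gives (B1) after thinning.

*Fibonacci maps.* Let $I^n$ be the principal nest, and let $J_n(x)$ be the component, containing $x$, of the set of points whose orbits meet $I^n$. The return times of $\omega(c)$ to $I^n$ are two consecutive Fibonacci numbers, which gives (B2) and (B3) after thinning. If the scaling factors stay away from 0 and 1, the Koebe principle gives (B1). Under negative Schwarzian derivative they do so for all orders $\ell>2$ [KN].

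*Quasicircles.* In case (C), $f|\Gamma$ is qs conjugate to a rotation [Pe]. Let $J_n(x)$ be the arc of radius $L^{-n-1}$ about $x$ in the linearizing coordinate, and let $q_n=CL^{n+1}$, with $L$ and $C$ large. Thus bounded geometry is automatic in case (C).

**Asymptotically conformal continuation.** In case (R), cover $P$ by finitely many disjoint charts as in the definition. Following [L], extend $\phi$ and $\psi$ by the Ahlfors–Beurling formula. The extension is $\mathbb R$-symmetric and $D\phi(x+iy)=\phi'(x)\,\mathrm{Id}+O(|y|^\gamma)$. So $f$ becomes quasiregular near $P$, with
$$\bar\partial f/\partial f=O(|y|^\gamma).\tag{1}$$

In both cases $f^{-1}\Gamma$ cuts a neighborhood of a point of $P$ of local degree $\ell$ into $2\ell$ closed *sectors*. Each is mapped homeomorphically onto a one-sided neighborhood of the image point. A side is *inert* if it contains only one sector at every critical point. This can happen only in case (C), the model being a Siegel disk. Near $\Gamma$ an inert side is forward invariant, and its points are called inert.

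**Complex pull-back.** We shall use the following standard fact [CJY, §2].

$(*)$ *Let $V\to B$ be a branched covering of disks, of bounded degree and dilatation. Then each component of the preimage of a hyperbolic disk of radius $r$ has hyperbolic diameter at most $b(r)$, where $b(r)\to0$ as $r\to0$.*

**Lemma 1.** *There are $\lambda<1$ and $s$ with the following property. Given $m$, let $n$ be large, $x\in P$ and $k\le q_{n+m}$. Let $V\ni x$ be the pull-back of $B_n(x_k)$ along the orbit of $x$. Then $f^k:V\to B_n(x_k)$ is a branched covering of disks, of degree at most $C_m$ and dilatation at most $1+C_m\lambda^n$, and $\operatorname{diam}V\le C_m\rho_n(x)$. If $k\le q_n$, then $V\supset3B_{n+s}(x)$.*

**Proof.** Let $T_j\ni x_j$ be the pull-backs in $\Gamma$ of $T_k=J_{n-1}(x_k)$. By (B2), $T_j\subset J_{n-1}(x_j)$. By (B1) and (B3), these arcs have intersection multiplicity at most $C_m$. In particular, boundedly many of them contain a critical point; call these steps critical.

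In case (R), choose $\delta$ with $\dim P<\delta<\gamma$. At most $C_mr^{-\delta}$ of the $T_j$ have length in $[r,2r]$, and all have length $O(3^{-n})$. Hence
$$\sum|T_j|^\gamma\le C_m\lambda^n.\tag{2}$$

Let $\omega(z,T)$ be the harmonic measure of an arc $T$, seen from $z$ in its side. Define the lens $L_\theta(T)=T\cup\{\omega(\cdot,T)>\theta\}$. For small $T$, its diameter is at most $C(\theta)\operatorname{diam}T$. Conversely, a hyperbolic ball of radius $R$ in the complement of $\Gamma\setminus T$, centered on $T$, lies in $L_{\theta(R)}(T)$. Both facts are elementary for a line and are invariant under qc maps.

We claim that a string of non-critical steps pulls a lens with parameter $\theta$ into a lens with parameter $\theta/2$, once $n$ is large.

In case (R), $\pi\omega$ is the angle subtended by the interval. Taking a root does not decrease it, by the maximum principle. The maps $\phi^{-1}$ and $\psi^{-1}$ change it by $O(|T_j|^\gamma+|T_{j+1}|^\gamma)$. Now use (2).

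In case (C), let $g$ be the inverse branch taking $T_{j+1}$ to $T_j$, defined on a one-sided neighborhood of fixed size. Fix a point $o$ in that side. The harmonic function $\omega(gz,T_j)-\omega(z,T_{j+1})$ is non-negative on $\Gamma$, and is at least $-C\omega(o,T_{j+1})$ on the rest of the boundary. Seen from the lens, this remaining boundary has harmonic measure $o(1)$ as $n\to\infty$. The total loss is therefore $o(1)\sum\omega(o,T_j)=o(1)$. The claim follows.

Now start with $2B_n(x_k)$, which lies in a lens over $T_k$, and pull it back up to and including the first critical step $j$. We get a small disk $V_j$, on which $f^{k-j}$ has bounded degree and, by (1) and (2), bounded dilatation. Moreover $V_j\cap\Gamma\subset T_j$. In case (R) this holds because $V_j\cap\mathbb R$ is connected, and in case (C) because $f|\Gamma$ is injective. By $(*)$ and the Schwarz lemma, the pull-back of a slightly smaller concentric disk lies in a lens over $T_j$, with a new parameter depending only on $m$.

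Continue in this way, shrinking the disk at each of the boundedly many critical steps, by a total factor less than 2. All the pull-backs of $B_n(x_k)$ then have diameter at most $C_m\operatorname{diam}T_j$. Together with (1) and (2), this proves the first assertions.

If $k\le q_n$, the pull-back of $\frac12B_n(x_k)$ contains $J_{n+2}(x)$ by (B2), and has bounded hyperbolic diameter in $V$. By the Koebe theorem, $V$ contains a disk about $x$ of radius comparable to $\rho_n(x)$. ∎

## §3. Expansion of the hyperbolic metric.

Let $d(z)$ be the Euclidean distance from $z$ to $P$. The *level* $n(z)$ is the largest $n$ such that $z\in B_n(x)$ for some $x\in P$; it is infinite on $P$. A point or an orbit segment is *deep* if its levels are large.

By (B1), $\rho_n(x)\asymp\rho_n(y)$ whenever $|x-y|=O(\rho_n(x))$. It follows that $d(z)\asymp\rho_{n(z)}(x)$ for the above $x$. Also, $P$ is uniformly perfect. So near $P$ the hyperbolic metric of $\hat{\mathbb C}\setminus P$ is comparable to $|dz|/d(z)$, and points at bounded distance have levels differing by a bounded amount.

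Write dist for this metric and $\Delta_r(z)$ for its disks. Multiply it by a constant so that, near $P$, each $\Delta_3(z)$ is a topological disk in $B(z,d(z)/2)$ on which $f$ is injective.

The *move* of $z$ is its orbit segment of length $\tau(z)=q_{n(z)-s}$. By Lemma 1, the level drops by at most $s$ during a move.

**Lemma 2.** *Every deep non-inert point $z\notin P$ lies within bounded distance of a point $w\notin P$ with $f^{\tau(z)}w\in P$. The orbit of $w$ keeps level at least $n(z)-C$.*

**Proof.** Let $z\in B_{n(z)}(x)$ and $l=n(z)-s-1$. In case (R) let $c$ be the marked point. In case (C) let it be a critical point with several sectors on the side of $z$. We first find a point $w'\notin\Gamma$, on the side of $z$ (on either side if $z$ is real), such that
$$|w'-c|\asymp d(w')\asymp\rho_l(c),\qquad f^{q_l+1}w'\in P.$$

Take $p\in P$ in $J_{l-2}(c)\setminus J_{l-1}(c)$. Unless $c$ is a real quadratic fold, $f(p)$ has a preimage $w'$ near $c$ on the required side. It stays a definite distance from $\Gamma$. In case (R) this is clear. In case (C) it holds because the points of $\Gamma$ near $f(p)$ have their only preimages in $\Gamma$ near $p$.

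For a real quadratic fold, let $p'$ be the other preimage of $f(p)$. By (B3), $c_b\in J_l(c)$ for some $1\le b\le q_l$. By Lemma 1, the rescaled maps $f^b$ accumulate, as $l\to\infty$, only on real holomorphic branched coverings $F$ over a disk containing $[p,p']$. Each has a critical value in $(p,p')$, so $F^{-1}[p,p']$ contains a non-real arc. If all preimages of $p$ and $p'$ were real, we could continue this arc until it closed up or reached $\mathbb R$ at both ends. It would then help to bound a domain with $\operatorname{Im}F=0$ on the boundary, which is absurd. So there is a non-real preimage, and compactness gives $w'$.

By (B3), $x_a\in J_l(c)$ for some $a<q_l$. Join $x_a$ to $w'$ within the side by a path of diameter $O(\rho_l(c))$. Lift it by $f^a$, starting from $x$ into the side of $z$; in case (R), reflect the lift if necessary. Let $w$ be its endpoint. By Lemma 1, $|w-x|=O(\rho_l(x))$. By $(*)$ and the Koebe and Schwarz lemmas, $f^a$ maps a disk of radius $\asymp\rho_l(x)$ about $w$ into the complement of $P$. Thus $d(w)\asymp d(z)$, and $\operatorname{dist}(z,w)$ is bounded. ∎

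Call a segment $z=z_0,\dots,z_k$ *$j$-short* if $k<q_{n(z)+j}$ and $|n(z_i)-n(z)|\le j$ for all $i\le k$.

**Lemma 3.** *Let $z_0,\dots,z_k$ be a deep segment outside $P$, with $z_0,\dots,z_{k-1}$ non-inert. Then $\Delta_1(z_k)$ pulls back univalently to a domain $W_k(z)\subset\Delta_2(z)$. For every $\eta>0$ there is $j$ such that $W_k(z)\subset\Delta_\eta(z)$ whenever the segment is deep enough, depending on $\eta$, and is not $j$-short.*

**Proof.** First let $k\le\tau(z)$, $n=n(z)$ and $z\in B_n(x)$. Given $\varepsilon>0$, choose $m$ large, and put $B=B_{n-s-m}(x_k)$. The set $\Delta_2(z_k)$ is hyperbolically far from $\partial B$. So on this set the hyperbolic metric of $B\setminus P$ is almost equal to ours.

Let $V$ be the pull-back of $B$ to $x$. Then $f^k:V\setminus f^{-k}P\to B\setminus P$ is an unbranched covering, whose dilatation tends to 1 as $n\to\infty$. Hence for $r\le2$ the pull-back of $\Delta_r(z_k)$ lies within $r+\varepsilon$ of $z$ in the metric of $V\setminus f^{-k}P$. In particular it lies in $\Delta_{r+\varepsilon}(z)$.

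If $k=\tau(z)$, then $V\setminus f^{-k}P$ also omits the point $w$ of Lemma 2. Its inclusion into the complement of $P$ then contracts on $\Delta_3(z)$ by a definite factor $\kappa<1$. So a complete move pulls $\Delta_r(z_k)$ into $\Delta_{\kappa r+\varepsilon}(z)$.

A general segment consists of complete moves and possibly a last incomplete one. This gives the first assertion.

Suppose that $W_k(z)\not\subset\Delta_\eta(z)$, where $\varepsilon\ll\eta$. Then the number of moves is bounded in terms of $\eta$. So is the gain of level from the beginning to the end of each move. Indeed, after a large gain the disk $\Delta_2$ is tiny on the scale of that move, and by Lemma 1 and $(*)$ its pull-back is tiny too. These two bounds control $k/q_{n(z)}$ and the final level, and bound all levels from below. An extremely deep intermediate point would make $z_k$ extremely deep, by Lemma 1. Thus the segment is $j(\eta)$-short. ∎

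**Corollary 4.** *Given $R$ and $\eta$, there is $j$ with the following property. Let $z_0,\dots,z_k$ be a sufficiently deep non-inert segment outside $P$. Then every path of length at most $R$ from $z_k$ lifts along the segment. The lift is covered by at most $R+1$ sets $W_k(\zeta)$, and its iterates stay within $2R+2$ of the $z_i$. If the segment is not $j$-short, the lift lies in $\Delta_\eta(z)$.*

**Proof.** Cut the path into pieces of length less than 1, and apply Lemma 3 to them in turn. The levels along all the orbits involved differ from those of the $z_i$ by at most $C(R)$. ∎

## §4. Shadowing.

From now on $h$ is an equivalence between $(f,P)$ and $(\tilde f,\tilde P)$. We extend it to a qc map $H_0$ of the sphere which takes $\Gamma$ to $\tilde\Gamma$.

In case (R), shrink each interval $J_n$ by a fixed factor close to 1, and take the disk with this diameter. Removing the disks of the next level leaves a domain with boundedly many round holes, of definite size and spacing. Map these domains to their counterparts by uniformly qc, $\mathbb R$-symmetric maps which are affine on the boundary circles, and glue.

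In case (C), $h$ is qs, so it has a qc extension to each side. On an inert side we choose the extension with more care. The Riemann map and reflection turn $f$ on that side into an analytic circle diffeomorphism. Its rotation number has bounded type, so it is analytically linearizable [H]. Hence we can take $H_0$ to be a *conformal conjugacy near $\Gamma$ on the inert side*.

In all cases $H_0B_n(x)$ is comparable to $\tilde B_n(hx)$, so $H_0$ changes levels by a bounded amount. It is also a quasi-isometry of the hyperbolic metrics.

Cover $P$ by finitely many of the local pictures of §2. Their sectors $S$ correspond naturally to sectors $\tilde S$ of $\tilde f$. Put
$$H_{k+1}=(\tilde f|\tilde S)^{-1}\circ H_k\circ f\quad\text{on }S.\tag{3}$$
This makes sense at $z$, and is independent of the local picture, provided that $z$ is close to $P$ and $H_k(fz)$ is close to $H_0(fz)$.

By induction, $H_k$ equals $h$ on $P$, respects the sides, and takes each real gap of $P$ into the corresponding gap. Hence the definitions on adjacent sectors agree, and $H_k$ is continuous. It is injective, and its inverse is given by the same rule with $f$ and $\tilde f$ interchanged. On an inert side $H_k=H_0$.

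**Lemma 5.** *If $z\notin P$ is deep and $k\le\tau(z)$, then $H_k(z)$ is defined and $\operatorname{dist}(H_0z,H_kz)\le C$.*

**Proof.** Let $n=n(z)$ and $z\in B_n(x)$. Pull back $B_{n-s}(x_k)$ along the orbit of $x$, and its $H_0$-image along the orbit of $hx$. By Lemma 1 all these pull-backs are small, so (3) applies at each step. Since $\tilde f^kH_k=H_0f^k$, the resulting map is uniformly qc on $3B_n(x)$. It agrees with $H_0$ on the uniformly perfect set $P$. Therefore $|H_kz-hx|$ and $\tilde d(H_kz)$ are both comparable to $\tilde\rho_n(hx)$. The same is true for $H_0z$, which lies in the same closed side. ∎

Over long times we have no control of the dilatation of $H_k$, and its domain falls apart. The displacement, however, stays bounded.

**Proposition 6.** *There are $M$ and a neighborhood $U=\{n(z)\ge N\}$ of $P$ with the following property. If $z\notin P$ and $z_0,\dots,z_{k-1}\in U$, then $H_k(z)$ is defined and $\operatorname{dist}(H_0z,H_kz)\le M$.*

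**Proof.** We shall choose a small $\eta$, then $M$, and then $N$. We argue by induction on $k$. The statement for $z_1$ shows that $\tilde z=H_k(z)$ is defined and deep. By continuity we may assume that $z_k\notin\Gamma$. The inductive assumption gives $\operatorname{dist}(H_0z_i,\tilde z_i)\le M$ for $1\le i\le k$.

We use the move of the *deeper* of the two points $z$ and $\tilde z$. Suppose first that $n=n(z)\ge n(\tilde z)$, and let $z\in B_n(x)$. Put $t=\min(k,\tau(z))$ and $u=H_t(z)$. By Lemma 5, $u$ is within bounded distance of $H_0z$. If $t=k$ or $z_t$ is inert, then $\tilde z=u$ and we are done.

Otherwise $t=q_{n-s}$. Join $u_t=H_0z_t$ to $\tilde z_t$ by a geodesic in their common side, and lift it along the orbit of $u$ by Corollary 4. The lifted paths never cross the boundary of a sector, so the final lift $\sigma$ joins $u$ to $\tilde z$. It is covered by at most $M+1$ sets $\tilde W_t(\zeta)$.

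Let $j=j(\eta)$ be as in Lemma 3, and so large that $3^{-j}\le\eta$. Consider the annuli
$$A_l=\tilde B_l(hx)\setminus\tilde B_{l+1}(hx),\qquad l\le n-s-2j.$$
They all surround $u$. If $\tilde W_t(\zeta)$ meets $A_l$, then
$$\operatorname{diam}\tilde W_t(\zeta)\le C\eta\,\tilde\rho_l(hx).\tag{4}$$
Indeed, $\tilde d(\zeta)\le2\tilde\rho_l(hx)$. If $n(\zeta)\le n-s-j$, the segment of $\zeta$ of length $t$ is not $j$-short, and (4) follows from Lemma 3. If not, then $n(\zeta)\ge l+j$, and already $\tilde d(\zeta)\le C3^{-j}\tilde\rho_l(hx)$.

By (4), it takes at least $1/(C\eta)$ of our sets to cross one annulus. So $\sigma$ crosses at most $C\eta(M+1)$ annuli, and
$$\tilde z\in\tilde B_{n-a}(hx),\qquad a\le C\eta M+C(\eta).$$
Both $\tilde z$ and $H_0z$ have level at most $n+C$. Their Euclidean distances to $\tilde P$ are therefore at least $C^{-a-1}\tilde\rho_{n-a}(hx)$. They lie in the same side, which is a quasi-disk, so
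$$\operatorname{dist}(H_0z,\tilde z)\le C(a+1)\le C\eta M+C(\eta).\tag{5}$$

If $n(\tilde z)>n(z)$, interchange the two maps. Since $H_0$ is a quasi-isometry, we obtain (5) with other constants. They do not depend on $M$, provided $N$ is large. Choose $\eta$ so that the coefficient of $M$ is at most $1/2$, and take $M\ge2C(\eta)$. ∎

For $z\in U$, let $T\le\infty$ be the time at which its orbit first leaves $U$. We say that $\tilde z$ *shadows* $z$ if:

1. for $i<T$, the point $\tilde z_i$ lies in $\tilde S$ whenever $z_i$ lies in $S$;
2. for $i\le T$, $\operatorname{dist}(H_0z_i,\tilde z_i)\le M$, and $\tilde z_i=H_0z_i$ if $z_i$ is inert or lies in $P$.

Let $H(z)$ be the set of shadows of $z$. It is non-empty, since it contains $H_T(z)$ if $T<\infty$, and every limit point of the $H_k(z)$ otherwise. We regard $H$ as a multi-valued map. Estimates for $H$ will always refer to all of its values. By definition,
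$$H|P=h,\qquad\tilde f(H(z))\subset H(fz)\quad\text{if }z,fz\in U.\tag{6}$$

Suppose in case (R) that $h$ extends to a conjugacy $\hat h$ of real neighborhoods, with $\hat hJ_n(x)=\tilde J_n(hx)$. By (B1), the points $\hat hz$ and $H_0z$ have comparable distances to each end of their gap. So they are a bounded hyperbolic distance apart. Enlarging $M$ in the definition of a shadow, we get
$$\hat h(z)\in H(z)\quad\text{for real }z.\tag{7}$$

**Corollary 7.** *For every $\eta$ there is $j$ such that $\operatorname{dist}(H(z),H_kz)\le\eta$ whenever $z\notin P$ and the segment $z_0,\dots,z_k$ is sufficiently deep and not $j$-short.*

**Proof.** If the segment meets $P$ or the inert side, then $H(z)=H_kz$. Otherwise a shadow $\tilde z$ is joined to $H_kz$ by the lift of a geodesic of length at most $M$. By Proposition 6, the segment of $H_kz$ is not $(j-C)$-short. Apply Corollary 4. ∎

## §5. Limit maps and invariant Beltrami differentials.

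Fix a non-principal ultrafilter on the indices $i$. Limits in $i$ are taken along it, which saves us from extracting subsequences.

A *window* is a sequence $(x^i,n_i)$ with $x^i\in P$ and $n_i\to\infty$. Rescaling $B_{n_i}(x^i)$ to the unit disk, we obtain a limit plane. It contains the limit $Q$ of $P$, and the limits of the sides. In this plane $d$ denotes the distance to $Q$. Two windows are *related* if their levels differ by a bounded amount.

A segment $z_0,\dots,z_k$ is *$(n,j)$-tame* if $k\le q_{n+j}$ and all its points have level at least $n-j$. Such a segment splits into $C(j)$ pieces of length at most $q_{n-j-s}$, and Lemma 1 applies to each of them. Hence $f^k$ is defined on a disk about $z$ of radius $\delta(j)$, in the units of level $n$, and has dilatation $1+O(\lambda^n)$ there. By $(*)$, the rescaled maps stay away from constants.

So a sequence of $(n_i,j)$-tame segments, whose initial points converge to $z$, defines a non-constant holomorphic map near $z$, with values in a related window. We call it a *limit map*. For fixed $j$, and windows of equal levels, these maps form a precompact family with no constant limits.

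**Lemma 8.** *For every $\eta$ there is $j$ such that every sufficiently deep disk $\Delta_\eta(z)$ contains the initial point of an $(n(z),j)$-tame segment which ends at the marked point $c$ or in the inert side.*

**Proof.** Otherwise take counterexamples $z^i$, with $j=i$ and $n_i=n(z^i)\ge i$. They converge to a point $z$ in a suitable window. Fix a large $j$, and follow each orbit until it ceases to be $j$-short. These segments are tame, so they do not meet the inert side. They define a limit map $F$.

If $F(z)\notin Q$, join the end of each segment to the point $w$ of Lemma 2, and lift this path by Corollary 4. We obtain tame segments which start in $\Delta_{\eta/2}(z^i)$ and end in $P$. So in either case some limit map takes an interior point of the limit disk to $Q$.

By (B3) and Lemma 1, for every $x\in P$ and large $l$ there is an $(l,C)$-tame segment which starts within $C\rho_l(x)$ of $x$ and ends at $c$. Limit maps are open. Taking $l-n_i$ to be a large constant, we can therefore concatenate the two segments. This is a contradiction. ∎

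**Lemma 9.** *On every disk $B(z,r)$ in a window there is a univalent limit map $F$ which either takes this disk into the inert side, or satisfies*
$$d(Fz)\le Cr|F'(z)|.\tag{8}$$
*The constant does not depend on the disk or the window.*

**Proof.** If $d(z)=O(r)$, or if the disk is inert, take the identity. Otherwise work with the approximating orbits. Let $k$ be the first moment at which $z_k$ lies in $P$, or is inert, or $W_k(z)\not\supset B(z,r)$.

By Lemma 3, all shorter segments are $j$-short, with $j$ independent of $i$. Hence $k$ is finite, and the orbits of all points of the disk are tame up to time $k$. The map $f^{k-1}$ takes the disk injectively into $\Delta_1(z_{k-1})$, where $f$ is injective. So $F=\lim f^k$ is univalent on $B(z,r)$.

If $Fz\in Q$, then (8) is trivial. Let $Fz\notin Q$. If $W_k(z)\not\supset B(z,r)$, then (8) is the Koebe $1/4$-theorem for $F^{-1}$. In the remaining case the image of the disk is inert. ∎

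When (8) holds, we can choose the target window so that $r|F'(z)|\asymp1$ and $Fz=O(1)$.

**Proposition 10.** *Suppose that a bounded measurable Beltrami differential $\mu$ is given on every window related to a given one. Suppose that these differentials are invariant under limit maps and vanish on the inert side. Then they all vanish.*

**Proof.** Let $z$ be a Lebesgue point at which $\mu(z)\ne0$. For small $r$, Lemma 9 gives a map satisfying (8). By the Koebe theorem, the image of $B(z,r/2)$ contains a disk of definite size at definite distance from $Q$. Apply Lemma 8 to that disk and compose the two maps. We get a limit map $\Phi_r$ on a disk $B(w_r,\delta r)\subset B(z,r)$, with $\delta$ independent of $r$. It takes $w_r$ to $c$ or to the closure of the inert side.

Rescale $B(w_r,\delta r)$ to the unit disk. Along a sequence $r\to0$, the $\Phi_r$ converge to a non-constant map $\Phi$, while $\mu$ converges in measure to the constant $\mu(z)$. In the inert case $\mu$ would vanish on a subdisk of definite size, which is impossible. So we may center the target windows at $c$, and $\Phi(0)=0$.

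For any fixed $m$, the critical point returns to its arc $m$ levels deeper along a tame segment, by (B3). This defines a limit map $G_r$ from the target window to itself, with $G_r'(0)=0$ and $|G_r(0)|\le3^{-m}$. Pass to a non-constant limit $G$. If $m$ is large, then $G(0)=\Phi(a)$, where $a$ is so close to 0 that $\deg_a\Phi\le\deg_0\Phi$.

On a slit neighborhood of 0, take a branch $A$ of $\Phi^{-1}G\Phi$ which tends to $a$ at 0. It preserves the non-zero constant differential $\mu(z)$. So $A'$ is real, and $A$ is affine. Then $G\Phi=\Phi A$ near 0, and
$$\deg_a\Phi=\deg_0(G\Phi)\ge2\deg_0\Phi,$$
a contradiction. ∎

## §6. Smoothness of the conjugacy.

To a window $(x^i,n_i)$ of $f$ corresponds the window $(hx^i,n_i)$ of $\tilde f$. We read $H$ in these coordinates. It is locally bounded, because its displacement from $H_0$ is bounded.

**Lemma 11.** *In every window $H$ converges locally uniformly to a homeomorphism $\mathbf H$ of the plane. The family of all these homeomorphisms and their inverses is locally equicontinuous.*

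**Proof.** For convergence to a continuous map it suffices to show the following: if $z^i$ and $\zeta^i$ have the same limit $z$, then any shadows of them have the same limit. For $z\in Q$ this follows from bounded displacement.

Let $z\notin Q$. Given $\eta$, fix a large $j$, and let $k_i$ be the first moment at which the segment of $z^i$ is not $j$-short. These segments are tame, so they define a limit map near $z$. Hence the segment of $\zeta^i$ of the same length is not $(j-C)$-short. By Corollary 7, $H$ is within $\eta$ of $H_{k_i}$ at both points.

By Proposition 6, the maps $H_{k_i}$ are defined and bounded on a fixed neighborhood of $z$, and the orbits of their values are tame. So these maps are uniformly qc, and thus equicontinuous. The two limits therefore differ by at most $2\eta$, and $\eta$ is arbitrary.

Interchanging $f$ and $\tilde f$, we get a continuous map $\tilde{\mathbf H}$ in the opposite direction. Corollary 7, applied to $H_{k_i}^{-1}$, shows that $\tilde{\mathbf H}$ takes $\lim H_{k_i}(z^i)$ to within $\eta$ of $z$. Letting $\eta\to0$ gives $\tilde{\mathbf H}\mathbf H=\mathrm{id}$. Likewise $\mathbf H\tilde{\mathbf H}=\mathrm{id}$.

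If equicontinuity failed, a diagonal choice would produce a window in which the first assertion fails. ∎

A shadow of a tame segment is tame. So by (6), every limit map $F$ has a counterpart $\tilde F$, which is holomorphic on the $\mathbf H$-image of the domain of $F$ and satisfies
$$\tilde F\circ\mathbf H=\mathbf H^*\circ F.\tag{9}$$
Here the star refers to the target window.

**Lemma 12.** *Every $\mathbf H$ is complex affine.*

**Proof.** Take $F$ on $B(z,r)$ from Lemma 9. By (9), $\tilde F$ is univalent too. In the inert case $\mathbf H$ is conformal near $z$.

Otherwise $F(B(z,r))$ contains a disk of definite size about $Fz$. By Lemma 11, $\tilde F^{-1}$ is then univalent on a disk of definite size about $\mathbf H^*Fz$. Apply the Koebe theorem and the equicontinuity of Lemma 11 to the three factors of $\mathbf H=\tilde F^{-1}\mathbf H^*F$. For a small constant $\delta$, the distances $|\mathbf H\zeta-\mathbf Hz|$ are then uniformly comparable over the circle $|\zeta-z|=\delta r$. As $z$ and $r$ are arbitrary, $\mathbf H$ is qc.

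By (9), the Beltrami differentials of the maps $\mathbf H$ satisfy the assumptions of Proposition 10. Hence these maps are conformal. ∎

Let us measure the non-linearity of $H$ by
$$e_n=\sup_{l\ge n}\ \sup_{x\in P}\ \inf_A\ \sup_{z\in B_l(x)}\frac{|A(H(z))-z|}{\rho_l(x)},$$
where $A$ runs over the invertible complex affine maps. Lemma 12 says that $e_n\to0$.

**Lemma 13.** *The numbers $e_n$ decay exponentially.*

**Proof.** Put $E_n=e_n+\lambda^{n/2}$. It is enough to find $m$ such that $E_{n+m}\le E_n/2$ for all $n\ge m$. Suppose that there is none. Then there are levels $l_i\to\infty$ and a window $(x^i,n_i)$, with $n_i-l_i\to\infty$, such that the non-linearity of $H$ on $B_{n_i}(x^i)$ is at least $\varepsilon_i/3$, where $\varepsilon_i=E_{l_i}\to0$.

In each related window, compose $H$ with an affine map so that
$$H=\mathrm{id}+\varepsilon_iv_i,\qquad|v_i|\le1\ \text{ on the unit disk}.$$
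A disk $B(z,r)$ with $d(z)=O(r)$ lies in some $B_l(y)$ of comparable size, where $l\ge l_i$ for large $i$. Hence
$$v_i=\text{affine}+O(r)\quad\text{on }B(z,r),\ \text{ if }d(z)=O(r).\tag{10}$$
Applying (10) to the disks $B(0,2^p)$, we see that the $v_i$ are locally bounded, and that their limits grow at most like $|z|\log|z|$.

Let $F=\lim g_i$ be a limit map on a disk, and let $\tilde g_i$ be the corresponding iterates of $\tilde f$. In our coordinates they also tend to $F$. Both $g_i$ and $\tilde g_i$ have dilatation $1+O(\lambda^{n_i})=1+o(\varepsilon_i)$. So on compact subsets they differ by $o(\varepsilon_i)$ from holomorphic maps $F_i$ and $\tilde F_i$. Expanding (6), we obtain
$$v_i^*\circ g_i=F'\,v_i+X_i+o(1),\qquad X_i=(\tilde F_i-F_i)/\varepsilon_i.\tag{11}$$
The functions $X_i$ are holomorphic, and (11) shows that they are locally bounded.

Now take an arbitrary disk $B(z,r)$, with $F$ from Lemma 9. On the image of $B(z,r/2)$, the function $v_i^*$ is either holomorphic or, by (8) and (10), within $O(r|F'(z)|)$ of an affine function. Dividing (11) by $F'$, we get, for large $i$,
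$$v_i=\text{holomorphic}+O(r)\quad\text{on }B(z,r/2),\tag{12}$$
with a constant independent of $z$ and $r$.

By the Cauchy estimate, the oscillation of $v_i$ on $B(z,r^2)$ is then $O(r)$, locally uniformly in $z$. So the $v_i$ converge locally uniformly to a continuous single-valued function $v$, which satisfies (12) as well. Convolving $v$ with a bump function of radius $r/2$, we see that $\mu=\bar\partial v$ is bounded. It vanishes on the inert side, and by (11) it is invariant under limit maps.

By Proposition 10, $v$ is entire. By the growth estimate, it is affine. So in the original window the non-linearity of $H$ on the unit disk is $o(\varepsilon_i)$, a contradiction. ∎

We can now prove the main result.

**Theorem I.** *Let $h$ be an equivalence between two systems with bounded geometry. In case (R), let the maps be of class $C^{1+\gamma}$ with $\gamma>\max(\dim P,\dim\tilde P)$; for instance, let them be $C^2$. Then there are $\alpha>0$ and a nowhere vanishing Hölder function $h'$ on $P$ such that*
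$$|h(y)-h(x)-h'(x)(y-x)|\le C|y-x|^{1+\alpha},\qquad x,y\in P.\tag{13}$$
*In case (R), $h$ extends to a $C^{1+\alpha}$ diffeomorphism of the line. Moreover, any conjugacy of real neighborhoods which extends $h$ and takes the $J_n$ to the $\tilde J_n$ satisfies (13) for all $x\in P$ and all real $y$ near $x$.*

**Proof.** By Lemma 13 there are $\beta<1$ and affine maps $L_n$ such that
$$|H-L_n|\le C\beta^n|L_n'|\,\rho_n(x)\quad\text{on }B_n(x).$$
Consecutive disks have comparable radii, so $L_{n+1}'/L_n'=1+O(\beta^n)$. Thus $L_n'$ converges to a number $h'(x)$, which is bounded away from $0$ and $\infty$ uniformly in $x$. For $y\in B_n(x)\setminus B_{n+1}(x)$ we get
$$|H(y)-h(x)-h'(x)(y-x)|\le C\beta^n|y-x|.$$
By (B1), $|y-x|\ge C^{-n-2}$, so $\beta^n=O(|y-x|^\alpha)$ for some $\alpha>0$. This gives (13) by (6), and the last assertion by (7).

Interchanging $x$ and $y$ in (13) shows that $h'$ is Hölder. In case (R) it is positive, and the Whitney theorem gives a $C^{1+\alpha}$ extension of $h$. This extension has positive derivative near $P$, and can be corrected on finitely many gaps to a diffeomorphism. ∎

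**Corollary 14.**

*(a) An order preserving conjugacy between bounded type solenoids of two $C^2$ interval maps, with the same periods and the same integer critical orders, is $C^{1+\alpha}$. The same holds for the critical sets of two $C^2$ Fibonacci maps of the same even order whose scaling factors stay away from 0 and 1.*

*(b) Let two $C^2$ maps of the interval or the circle be conjugate by a qs homeomorphism which preserves the integer orders of the critical points. If $\omega(c)\ni c$ is a Cantor set with bounded geometry, then the conjugacy is $C^{1+\alpha}$, with non-zero derivative, at every point of $\omega(c)$.*

*(c) An orientation preserving conjugacy between two quasicircles of type (C), which matches the critical points together with their numbers of sectors on each side, satisfies (13).*

**Proof.** Parts (a) and (c) follow from the examples of §2. In (b), take the images of the $J_n$ as the $\tilde J_n$. Conditions (B2) and (B3) are topological, and (B1) holds after thinning because the conjugacy is qs. ∎

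In the setting of [CS] the conjugacy is qs by the main theorem of that paper, so (b) gives the conjecture stated there. Part (c) applies to all bounded type Siegel disks of rational maps of degree at least two, since their boundaries are quasicircles containing a critical point [Z].

## §7. Sharp regularity.

The dimension entered the proof only through the sum (2). When this sum is large, a definite change of geometry can be spread along a cycle at almost no cost, as in Denjoy's construction. Other phenomena in low smoothness are studied in [CMMT].

**Theorem II.** *Let $f(x)=x^2+a$ be infinitely renormalizable of bounded type, $P=\omega(0)$, and $0<\gamma<\dim P$. Then there is a $C^{1+\gamma}$ diffeomorphism $\phi$, arbitrarily close to the identity, with the following property. The critical set of $\tilde f=f\circ\phi$ has bounded geometry and is equivalent to $P$, but the equivalence does not extend to a $C^1$ diffeomorphism.*

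**Proof.** Let $S_n=\sum|J|^\gamma$, the sum being over the cycle of level $n$. These sums are unbounded. Otherwise $\sum|J|^{\gamma'}$ would converge over all levels together, for every $\gamma'>\gamma$, and (B1) would give $\dim P\le\gamma$.

We describe one perturbation. Let $K_1\ni f(0),\dots,K_q\ni0$ be a cycle with $S_n$ large. Take a smooth vector field supported well inside $K_q$, with bounded $C^2$ norm after rescaling. Choose it so that its time-one map changes, by a definite amount, the ratio formed by three well separated points of $P$. Spread it over the $K_j$ by the diffeomorphisms $f^{q-j}:K_j\to K_q$. By the real bounds and the Koebe theorem, the rescaled fields remain bounded in $C^2$. Their flow $\psi^t$ commutes with $f$ on $K_1,\dots,K_{q-1}$.

Choose numbers $t_j\in[0,1]$ such that
$$t_1=t_q=0,\qquad\max t_j=1,\qquad|t_{j+1}-t_j|\le C|K_j|^\gamma/S_n.$$
For $j<q$, put $\Psi=\psi^{t_j}$ and $\chi=\psi^{t_{j+1}-t_j}$ on $K_j$. Let both maps be the identity elsewhere. Then $\Psi$ is uniformly bi-Lipschitz, and conjugates $f$ to $f\circ\chi$ on the cycle. On the interval where $t_j=1$ it changes the ratio of a triple in $P$ by a definite amount. On the other hand,
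$$\|\chi-\mathrm{id}\|_{C^{1+\gamma}}\le C\max_j\frac{|t_{j+1}-t_j|}{|K_j|^\gamma}\le\frac C{S_n}.$$

Since $\Psi$ is smooth, it is almost affine, in $C^3$, on the intervals of much deeper levels. So we can repeat the construction for $f\circ\chi$ with the same constants, and so on, along levels $n_1\ll n_2\ll\dots$ If these grow fast enough, then $\chi_1\circ\dots\circ\chi_k$ converges in $C^{1+\gamma}$ to a diffeomorphism $\phi$ close to the identity. The maps $\Psi_k\circ\dots\circ\Psi_1$ converge to a homeomorphism $h$. It conjugates $f$ to $f\circ\phi$ on $P$, and takes cycles of intervals to cycles of intervals.

On any bounded range of levels at most two of the $\Psi_k$ affect the geometry. The earlier ones are almost affine there, and the later ones preserve the intervals of these levels. Hence the new cycles satisfy (B1) after thinning. Finally, $h$ changes the ratios of arbitrarily small, well separated triples in $P$ by a definite amount, which a $C^1$ diffeomorphism cannot do. ∎
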